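\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Reg}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Approximating invertible deformations in energy]{The Lavrentiev gap and \\ approximating invertible deformations in energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\ge3$, invertible deformations of class $\W^{1,p}$, $p>n$, can be approximated in norm and in elastic energy by piecewise polynomial deformations that are injective almost everywhere. The energy may blow up like a power of $\abs{\log\det}$, or like $\det^{-q}$ with $q<1/(n-1)$. It follows that the pure displacement problem for such energies has no Lavrentiev gap.
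\end{abstract}
\maketitle

\section{Introduction}

A deformation of an elastic body must preserve orientation and must not make the body penetrate itself. Mollification and interpolation destroy both properties. They also destroy the finiteness of the stored energy, whose model is
\begin{equation}\label{energy}
\int_\Omega \abs{Du}^p+h(J_u),\qquad J_u=\det Du,
\end{equation}
where $h(t)\to\infty$ as $t\downarrow0$ and $h(t)=\infty$ for $t\le0$. For $p>n$ and convex $h$, minimizers exist by the work of Ball~\cite{Ba77}. Whether they can be reached through simple admissible mappings is a separate matter. This is the Ball--Evans problem~\cite{Ba01} in the form that its applications require; see~\cite[Open problem 4]{He}.

\begin{question}\label{quest}
Can an invertible deformation of finite energy be approximated by piecewise smooth invertible deformations, both in $\W^{1,p}$ and in energy?
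\end{question}

We answer this affirmatively in all dimensions $n\ge3$, for $p>n$ and for a class of functions $h$ that contains the usual logarithmic ones. Invertibility is understood as in the theorem of Ball~\cite{Ba81} and the condition of Ciarlet and Ne\v cas~\cite{CN}. Precisely, let $\Omega,\Omega^*\subset\R^n$ be bounded domains. An \emph{invertible deformation} is a continuous proper mapping $u\colon\Omega\to\Omega^*$ of class $\W^{1,p}(\Omega)$ such that $J_u>0$ a.e.\ and almost every point of $\Omega^*$ has exactly one preimage. Every $\W^{1,p}$-homeomorphism with positive Jacobian is an example.

The function $h\colon(0,\infty)\to[0,\infty)$ is assumed to be convex and nonincreasing, and to satisfy
\begin{equation}\label{barrier}
1+h(st)\le C\,s^{-q}\bigl(1+h(t)\bigr)\quad (0<s\le1,\ t>0)\qquad\text{for some } 0<q<\tfrac1{n-1}.
\end{equation}
This allows $h(t)=t^{-q}$ and $h(t)=\log_+^m(1/t)$, $m\ge1$. We call a continuous mapping \emph{piecewise polynomial} if it is a polynomial on each simplex of a locally finite triangulation.

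\begin{theorem}[Approximation in energy]\label{thmapprox}
Let $p>n\ge3$ and let $u\colon\Omega\to\Omega^*$ be an invertible deformation with $h(J_u)\in\mathscr L^1(\Omega)$. For every $\epsilon>0$ there is an invertible deformation $w\colon\Omega\to\Omega^*$, piecewise polynomial of degree at most $n$, such that
\begin{enumerate}[(i)]
\item $w-u\in\W^{1,p}_\circ(\Omega)$;
\item $\norm{w-u}_{\mathscr L^\infty(\Omega)}+\norm{Dw-Du}_{\mathscr L^p(\Omega)}\le\epsilon$;
\item $\norm{h(J_w)-h(J_u)}_{\mathscr L^1(\Omega)}\le\epsilon$.
\end{enumerate}
If $\Omega^*=\Omega$ and $u=\id$ outside a compact subset of $\Omega$, then $w$ can be chosen with the same property. It is then Lipschitz.
\end{theorem}

Approximation in norm alone has been studied extensively. Iwaniec, Kovalev and Onninen approximated planar Sobolev homeomorphisms by diffeomorphisms for $p=2$ in~\cite{IKO1} and for $1<p<\infty$ in~\cite{IKO2}. Hencl and Pratelli~\cite{HP} settled $p=1$, and the recent preprints~\cite{OA} treat dimension three. For $n\ge4$ there are counterexamples when $p<[n/2]$, see~\cite{HV,CHT}. Convergence in norm gives no lower bound on the Jacobians, so these theorems do not yield~(iii). The lack of an approximation in energy is discussed in~\cite{CD,He}.

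The mappings $w$ that we construct are not homeomorphisms in general, even when $u$ is one: they collapse certain polyhedral hypersurfaces to points. Thus we do not settle the problem of approximation by diffeomorphisms for $n\ge4$. They are, however, admissible in the variational problem, and this is what the following application needs.

Ball~\cite{Ba02} asked whether the infimum of the elastic energy over Lipschitz deformations can exceed the infimum over Sobolev deformations, when the growth conditions make all deformations of finite energy continuous. Such a \emph{Lavrentiev gap} occurs for certain planar energies and boundary constraints~\cite{FHM}, and in a problem with self-contact~\cite{AKM}. See also~\cite{BHMR} for the neo-Hookean model. We show that it does not occur in the pure displacement problem for energies that grow like~\eqref{energy}. No convexity of the energy is assumed.

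\begin{theorem}\label{thmlav}
Let $p>n\ge3$, let $\Omega$ be a bounded Lipschitz domain, and let $u_0\colon\overline\Omega\to\R^n$ be an orientation-preserving bi-Lipschitz embedding. Let $W(F)$ be infinite for $\det F\le0$, and for $\det F>0$ let it be continuous with
\begin{equation}\label{growth}
c\bigl(\abs F^p+h(\det F)\bigr)-C\le W(F)\le C\bigl(1+\abs F^p+h(\det F)\bigr),\qquad c>0.
\end{equation}
Then every $u\in u_0+\W^{1,p}_\circ(\Omega)$ of finite energy is the $\W^{1,p}$-limit of Lipschitz mappings $u_j$, injective a.e.\ and equal to $u_0$ near $\partial\Omega$, with $W(Du_j)\to W(Du)$ in $\mathscr L^1(\Omega)$. In particular,
\[
\inf_{u\in u_0+\W_\circ^{1,p}(\Omega)}\int_\Omega W(Du)\;=\inf_{\substack{u\ \mathrm{Lipschitz}\\ u=u_0\ \mathrm{on}\ \partial\Omega}}\int_\Omega W(Du).
\]
\end{theorem}

For affine $u_0$ this says that Morrey's quasiconvexity of such $W$ is equivalent to the $\W^{1,p}$-quasiconvexity of Ball and Murat~\cite{BM}.

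As in~\cite{IKO1}, we divide the target into cubes and rebuild the mapping on their preimages. Harmonic replacement is no longer injective when $n\ge3$, so we proceed differently. We interpolate $u$, losing injectivity, and then perform surgery on the interpolant until the preimage of every face of every cube is connected. These preimages may have complicated topology. Nevertheless, connectedness is enough to map each of them onto its face with the volume spread evenly.

The surgery is classical in its qualitative form. It underlies Hopf's degree theorem and is related to Walsh's theorem on monotone mappings~\cite{Wa}. Our task is to do it with a bounded amount of work in each simplex. Rounding of real cochains and finite lists of local models serve a similar purpose in~\cite{CDMW}.

\section{Background}

The area and degree formulas hold for mappings in $\W^{1,p}$, $p>n$; see~\cite{FG}. When $u=\id$ outside a compact set $E$, we extend $u$ by the identity and regard it as a mapping of $\R^n$ onto $\R^n$. We call this the \emph{compactly supported case}. The next lemma covers it as well.

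\begin{lemma}\label{monotone}
Let $u\colon\Omega\to\Omega^*$ be an invertible deformation.
\begin{enumerate}[(a)]
\item $\int_{u^{-1}(Z)}J_u=\abs Z$ for Borel sets $Z\subset\Omega^*$. In particular, preimages of null sets are null.
\item The preimage of a connected open set is connected.
\item Let $T\subset\Omega^*$ be a closed cube and $\Sigma\subset u^{-1}(T)$ a closed connected polyhedral hypersurface. Then the bounded region enclosed by $\Sigma$ lies in $u^{-1}(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the area formula. In (b), each component of the preimage is mapped properly to the given set. Its degree is positive because $J_u>0$, and the degrees add up to one.

In (c), the set $u^{-1}(\Omega^*\setminus T)\cup\partial\Omega$ is connected, by (b) and properness. It misses $\Sigma$ and contains points outside $\Sigma$, so it lies outside $\Sigma$.
\end{proof}

In the compactly supported case, (b) also gives $u^{-1}(y)=\{y\}$ for $y\notin E$.

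\subsection*{Grids}
Let $\gamma>0$ be a bounded function on a domain, with small Lipschitz constant, that tends to zero at the boundary. Its \emph{grid} consists of the maximal closed dyadic cubes $T$ in the domain whose side is at most $\min_T\gamma$. The sides are comparable to $\gamma$. In a region where $\gamma$ varies by a factor of at most $3/2$, at most two sizes occur. The \emph{cells} of the grid are those faces, of all dimensions, that are not subdivided by faces of smaller cubes. Each cell $D$ is a cube whose boundary is a union of cells. We write $D^\circ$ for its relative interior and $Y^d$ for the union of the cells of dimension at most $d$.

For piecewise linear (PL) topology we refer to~\cite{RS}. A proper PL mapping $g$ is \emph{transverse} to a grid in its target if it is affine on the simplices of a triangulation, and its restriction to each open simplex is transverse to every $D^\circ$. The coordinates of $g$ normal to a cell then form, locally, a product projection. Hence
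\[
M_D:=g^{-1}(D)
\]
is a compact PL manifold of the same dimension as $D$, with boundary $g^{-1}(\partial D)$. Transversality can be achieved by a small perturbation of the values at the vertices, and it is stable under such perturbations.

\subsection*{Bounded complexity}
Let $\T$ be a triangulation whose vertex stars have finitely many shapes up to translation and dilation. We shall attach PL data to it: subdivisions, mappings, arcs, integer labels, and the part of the target grid near the image. The data have \emph{bounded complexity} if their restrictions to the stars of $\T$ belong to a fixed finite list, up to translations and dilations of the domain and of the target.

We use the following principle repeatedly. Suppose that each simplex carries a task, which is to choose some PL objects within combinatorial distance $k$ of it. Suppose that the requirements involve only the data in that region, including the objects chosen earlier, and that they can always be met. \emph{Then all the tasks can be carried out with bounded complexity.}

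To see this, color the simplices with boundedly many colors so that the regions belonging to one color are far apart. For each of the finitely many possible data fix one solution, and use it on all simplices of the first color. The complexity remains bounded, and we pass to the next color. The principle is local: the outcome on a simplex is determined by the data within a combinatorial distance that depends only on $k$ and on the shapes in $\T$.

\section{Approximating invertible deformations, Theorem~\ref{thmapprox}}

\begin{proof}[Proof of Theorem~\ref{thmapprox}]
The construction takes five steps. Step~1 produces a PL interpolant $g$ of $u$. Steps 2--4 make the preimages of cells connected, in order of increasing dimension. Step~5 defines $w$ on these preimages and estimates its energy. Three auxiliary results, which do not involve $u$, are proved in Section~\ref{secaux}.

There are four parameters, all powers of two. The large numbers $K,Q,N$ and the small number $\delta$ will be chosen in this order. Constants denoted by $C$ or $L$ depend only on $n,p,h$. Those denoted by $C_*$ may also depend on $K$ and $Q$. None of them depends on $N$ or $\delta$.

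\medskip
\noindent{\bf Step 1.} \emph{Interpolation.}
In $\Omega^*$ we use the grid of the function
\[
\gamma(y)=\min\{\delta,\sqrt\delta\,\dist(y,\partial\Omega^*)\}.
\]
In the compactly supported case we take $\gamma\equiv\delta$ on $\R^n$.

Fix $r=(n+p)/2$ and set $\Lambda=1+(\mathcal M\abs{Du}^r)^{1/r}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\Lambda\in\mathscr L^p(\Omega)$. Let $\rho(x)$ be the supremum of the radii $t$ for which $B(x,t)$ lies in the domain of $u$ and
\begin{equation}\label{stop}
t+\Bigl(t^{r-n}\int_{B(x,t)}\abs{Du}^r\Bigr)^{1/r}\le\inf_{B(x,t)}\gamma\circ u .
\end{equation}
This condition passes to smaller balls, so $\rho$ is positive and $1$-Lipschitz. Since $\gamma\circ u$ tends to zero at the boundary, equality holds in~\eqref{stop} for $t=\rho(x)$. By Morrey's inequality, the oscillation of $u$ on $B(x,\rho(x))$ is at most $C\gamma(u(x))$. For small $\delta$ the function $\gamma\circ u$ is therefore nearly constant on this ball, and
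\begin{equation}\label{ratio}
1\le\frac{\gamma(u(x))}{\rho(x)}\le C\Lambda(x).
\end{equation}

Fix $\theta\in\R^n$ such that $1,\theta_1,\dots,\theta_n$ are rationally independent. In the domain, take the grid of $\rho/(100n)$, formed from the dyadic cubes translated by $\delta\theta$. Let $\T$ be its barycentric subdivision. The simplices of $\T$ have size comparable to $\rho$, and the stars have finitely many shapes.

A \emph{block} is a dyadic cube $B$ of side $N\delta$ such that $\gamma=\delta$ on $4B$. It is \emph{good} if there is an affine mapping $A$ with $\det DA>0$ and $\abs{DA},\abs{DA^{-1}}\le K$ such that $u$ is defined on $P=A^{-1}(3B)$ and
\begin{equation}\label{good}
\sup_P\abs{u-A}\le\frac\delta Q,\qquad
\int_P\abs{Du-DA}^p+\abs{h(J_u)-h(\det DA)}\le\frac{\delta^n}Q .
\end{equation}
Lemma~\ref{monotone}(b) then shows that $u^{-1}(2B)\subset P$. If $N$ is large in terms of $K$, it follows from~\eqref{stop} and~\eqref{good} that $\rho\ge\delta/C(K)$ on $u^{-1}(B)$.

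Let $v$ be a vertex of $\T$. If $u(v)$ lies in a good block, let $g_0(v)$ be a nearest point of $\delta(\theta+Q^{-1}\Z^n)$. Otherwise let $g_0(v)$ be a nearest point of $s(\theta+\Z^n)$, where $s$ is the side of a grid cube containing $u(v)$. Extend $g_0$ affinely over the simplices. Then $\abs{g_0-u}\le C\gamma\circ u$, so $g_0$ is proper and has degree one.

The mapping $g_0$ is transverse. Indeed, suppose transversality fails for a cell of codimension $k$. By Carath\'eodory's theorem, a convex combination of at most $k$ vertex values then has $k$ rational coordinates. Each vertex value is a rational point plus a positive rational multiple of $\theta$. Solving for $\theta$ puts $k$ of its coordinates in the convex hull of at most $k$ rational points of $\R^k$. This contradicts the choice of $\theta$.

Let $\Reg(L)$ be the set of points that lie in a good block, at distance greater than $L\delta$ from its boundary. Let $B'$ be a good block shrunk by a sufficiently large multiple $C\delta$. On the convex set $A^{-1}(B')$ we have
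\begin{equation}\label{close}
\abs{Dg_0-DA}\le C(K)/Q .
\end{equation}
For large $Q$, therefore, $g_0$ is bi-Lipschitz on this set. Consequently there is a constant $L$ such that $g_0$ is a homeomorphism over $\Reg(L)$.

In the compactly supported case we add to $\Reg(L)$ all points at distance greater than $(5nN+L)\delta$ from $E$. The blocks near such points are good, and for large $Q$ the vertices of $\T$ there already lie in $\delta(\theta+Q^{-1}\Z^n)$. So $g_0=\id$ on the added set.

We now modify $g=g_0$ a bounded number of times. It will remain transverse and will keep the following properties, with $L$ increasing at each stage.
\begin{enumerate}[(P1)]
\item $\abs{g-u}\le L\,\gamma\circ u$.
\item $g^{-1}(\Reg(L))=g_0^{-1}(\Reg(L))$, and $g=g_0$ on this set.
\item $g$ has bounded complexity, with a list that depends on $n,p,K,Q$. On the simplices whose images are farther than $L\delta$ from all good blocks, the list depends only on $n,p$.
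\end{enumerate}

\medskip
\noindent{\bf Step 2.} \emph{Every vertex of the grid gets exactly one preimage.}
Let $y$ be a vertex with more than one preimage, and put $s=\gamma(y)$. The signs of the preimages add up to one. Points of opposite signs may be far apart, and we have to cancel them without sending too many paths through one simplex.

Choose a smooth nonnegative $n$-form $\omega$ of integral one, supported in a ball about $y$ that misses the images of the $(n-1)$-simplices of $\T$. By (P3) we can have $\abs\omega\le C_*s^{-n}$. For an $n$-simplex $S$, the number $\int_Sg^*\omega$ is the sign of the preimage of $y$ in $S$, or zero if there is none. Assign each preimage to a vertex of its simplex, and let $c_v$ be the sum of the signs assigned to $v$. With $\chi_v$ denoting the hat functions of $\T$, put
\[
a_v=\int\chi_v\,u^*\omega,\qquad b_v=\int\chi_v\,g^*\omega .
\]
Since $J_u>0$, we have $a_v\ge0$. Also $\sum a_v=1$.

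A \emph{flow} is an antisymmetric function $f(v,v')$ on the edges of $\T$. Its divergence at $v$ is $\sum_{v'}f(v,v')$. Redistributing each sign among the vertices of its simplex exhibits $b-c$ as the divergence of a flow bounded by $C$.

The straight homotopy from $g$ to $u$ gives $u^*\omega-g^*\omega=d\beta$ in the sense of distributions. Here $\beta$ is supported in $\{\abs{u-y}\le Cs\}$, and
\[
\abs\beta\le C_*s^{1-n}(\abs{Du}+\abs{Dg})^{n-1}.
\]
Since $\sum\chi_{v'}=1$,
\[
a_v-b_v=-\int d\chi_v\wedge\beta=\sum_{v'}\int(\chi_v\,d\chi_{v'}-\chi_{v'}\,d\chi_v)\wedge\beta .
\]
By~\eqref{stop}, each term on the right is bounded by $C_*\rho^{-1}s^{1-n}(s/\rho)^{n-1}\rho^n=C_*$. Thus $a-c$ is the divergence of a flow bounded by $C_*$. Far from the good blocks, $C_*$ can be replaced by $C$ in all these estimates.

Join an extra vertex to each $v$ by two edges, carrying $c_v$ and $a_v$ in opposite directions. This makes the flow a circulation on a finite graph. By the integrality theorem for circulations~\cite[Theorem 11.2]{Sch}, each of its values can be rounded up or down so that the result is an integer circulation. We obtain a bounded integer flow $f$, with no larger support, such that
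\[
c_v+\sum_{v'}f(v,v')
\]
equals one at a single vertex and zero at all others.

Whenever $f(v,v')>0$, use Lemma~\ref{birth} to create $f(v,v')$ pairs of preimages of $y$ inside a simplex containing this edge. Assign the positive points to $v$ and the negative ones to $v'$. Apart from one point in all, the points assigned to each vertex now split into pairs of opposite signs.

We cancel each such pair by Lemma~\ref{surgery}. We take for $U$ the open star of the vertex, and for $V$ a ball of radius $Cs$ about $y$. The hypothesis on fundamental groups holds because $V\setminus Y^0$ is simply connected.

This is done for all $y$ together. First we create all the pairs, then we choose disjoint arcs, and then we perform the cancellations in disjoint neighborhoods of the arcs. Each simplex is involved for boundedly many $y$, so the bounded complexity principle gives (P3). Property (P1) is clear. So is (P2), since no vertex in $\Reg(L)$ needed treatment.

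\medskip
\noindent{\bf Step 3.} \emph{Cells of dimension $d=1,\dots,n-2$.}
Suppose that the cells of dimension less than $d$ have connected preimages. We make $M_D$ connected for every $d$-cell $D$, without changing $g^{-1}(Y^{d-1})$.

Let $R$ be a power of two, large in terms of the current $L$. Take the cubes of the grid of $R\gamma$, enlarge them concentrically by the factor $9/8$, and call their interiors \emph{boxes}. Each box is a union of open cells of our grid. Near any point the cubes in question have sides $\ell$ or $2\ell$, where $\ell$ is comparable to $R\gamma$. Disjoint boxes are then at least $3\ell/4$ apart, and each ball of radius $\ell/16$ lies in a box.

For an $n$-simplex $S$ of $\T$, let $V_S$ be the union of the boxes that meet $u(S)$. If $R$ is large, $g(S)\subset V_S$. If $S$ and $S'$ share a facet, the boxes that meet $u(S\cup S')$ intersect pairwise. Being products of intervals, they have a common point. Hence $V_S$ and $V_S\cap V_{S'}$ are star-shaped. We also have:
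\begin{equation}\label{chain}
\text{the family }\{S\colon D^\circ\subset V_S\}\text{ is connected through facets.}
\end{equation}
Indeed, let $O$ be the union of the boxes containing $D^\circ$. The family consists of the simplices that meet $u^{-1}(O)$, and this open set is connected by Lemma~\ref{monotone}(b).

Next we produce connected open sets $U_S\supset S^\circ$ with $g(U_S)\subset V_S$ such that
\begin{enumerate}[(a)]
\item $U_S$ meets $M_D$ for every $d$-cell $D$ with $D^\circ\subset V_S$;
\item $g$ maps $\pi_1(U_S\setminus g^{-1}(Y^d))$ onto $\pi_1(V_S\setminus Y^d)$.
\end{enumerate}

Call $S$ \emph{regular} if $V_S\subset\Reg(L)$. If $S$ is not regular, let $U_S=S^\circ$. We obtain (a) by applying Lemma~\ref{birth} in disjoint small balls inside $S$, once for each cell. For $d<n-2$ the group $\pi_1(V_S\setminus Y^d)$ is trivial. For $d=n-2$ it is generated by finitely many conjugates of small circles around $d$-cells, because $V_S$ is simply connected. One more application of Lemma~\ref{birth} for each generator, near a common base point, gives (b).

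If $S$ is regular, let $U_S$ be $g_0^{-1}(V_S)$ with the closed small balls just used removed. Each of these balls is mapped by $g_0$ into an open $n$-cell, and removing it does not affect fundamental groups since $n\ge3$. As $g_0$ is a homeomorphism over $V_S$, both (a) and (b) hold. This set $U_S$ meets at most $C_*$ simplices.

For $S,S'$ sharing a facet, let $U$ be the union of $U_S$, $U_{S'}$ and the open facet, and let $V=V_S\cup V_{S'}$. The set $(V_S\cap V_{S'})\setminus Y^d$ is connected. By van Kampen's theorem, (b) holds for the pair $U,V$. Thus Lemma~\ref{surgery} can join any two components of $M_D$ that meet $U$.

Form the graph whose vertices are the components of $M_D$, two of them being adjacent if they meet a common set $U$. Every component meets some $S^\circ$ with $D^\circ\subset V_S$. By (a) and~\eqref{chain}, the graph is connected. Choose a spanning tree for each $D$. Choose disjoint arcs for all edges of all these trees, and then apply Lemma~\ref{surgery} in disjoint neighborhoods of the arcs. This replaces $M_D$ by the connected sum of its components, which is connected. For $d=1$, note that by Step~2 one component is an arc and the others are circles.

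The new values lie in the sets $V$, so (P1) persists. The trees are chosen globally, but they enter each task only as a choice among boundedly many pairs of components of $M_D\cap U$. So the bounded complexity principle applies. When choosing the arcs, and again when performing the surgeries, we treat first the tasks that involve no regular simplex. Their radius is independent of $K$ and $Q$. The remaining tasks affect only simplices that are mapped within $C\delta$ of a good block. This proves (P3).

Finally, spheres were created only in simplices that are not regular, and surgery was needed only for cells with disconnected preimage. All changes therefore took place over a $C\gamma$-neighborhood of the complement of $\Reg(L)$. This proves (P2).

\medskip
\noindent{\bf Step 4.} \emph{Cells of dimension $n-1$ and $n$.}
Here we change the sets $M_D$ instead of the mapping. If $D$ is an $(n-1)$-cell, then $g^{-1}(\partial D)$ is connected by Steps 2 and 3, since $\partial D$ is connected. Redefine $M_D$ to be the component of $g^{-1}(D)$ that contains this set. The other components are closed hypersurfaces, which we call \emph{stray}.

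Let $\Gamma$ be the union of all $M_D$ with $\dim D\le n-1$. It is connected, noncompact, and disjoint from the stray hypersurfaces. By (P1) and Lemma~\ref{monotone}(c), the region enclosed by a stray hypersurface over $D$ is mapped by $u$ into a cube of side $C\gamma$ around $D$. In particular, this region does not meet $\Gamma$.

Now let $D$ be an $n$-cell. The union of the sets $M_{D'}$, $D'\subset\partial D$, is a connected component of the boundary of $g^{-1}(D)$. Take the component of $g^{-1}(D)$ that contains it. Its other boundary components are stray, and it lies outside them because it meets $\Gamma$. Add to it the regions they enclose, and call the result $M_D$.

These sets have disjoint interiors. Their union is closed, because the family is locally finite, and it contains a neighborhood of $\Gamma$. Hence the union is also open, and it is the whole domain.

We have arrived at a decomposition of the domain into compact connected PL manifolds $M_D$, one for each cell. They meet as the cells do, and
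\begin{equation}\label{decomp}
\dim M_D=\dim D,\qquad\partial M_D=\bigcup_{D'\subset\partial D}M_{D'} .
\end{equation}
For each $n$-cell $D$ we have $M_D\subset u^{-1}(D^+)$, where $D^+$ is the concentric enlargement of $D$ by a sufficiently large factor $C$.

Cut the simplices on which $g$ is affine along the preimages of the cells, and subdivide barycentrically. In the resulting triangulation every $M_D$ is a subcomplex. By (P3), its simplices have finitely many shapes and have size comparable to $\rho$.

\medskip
\noindent{\bf Step 5.} \emph{Definition of $w$ and the estimates.}
We define $w\colon M_D\to D$ by induction on $\dim D$. In doing so we rescale $D$ to unit size, regard each simplex of $M_D$ as a regular simplex with unit edges, and use the weight $\mu=\rho^n$. We claim that $w$ can be made $C_*$-controlled on every $M_D$ of positive dimension, in the sense of Definition~\ref{control}.

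If $D\subset\Reg(L)$, put $w=g_0$ on $M_D$. This mapping is bi-Lipschitz, and hence controlled. For the other cells we proceed as follows.
\begin{itemize}
\item If $D$ is a vertex, then $M_D$ is a point, which we send to $D$.
\item If $D$ is an edge, then $M_D$ is an arc. We map it onto $D$ by a PL homeomorphism. Half of the length of $D$ is shared among the edges of $M_D$ in proportion to their weights, and the other half is added to the share of the first edge.
\item If $\dim D\ge2$, then by~\eqref{decomp} the mapping is already defined on $\partial M_D$. It is controlled there, being assembled from controlled pieces. We extend it by Proposition~\ref{inflate}.
\end{itemize}

The result is continuous and piecewise polynomial of degree at most $n$, and
\begin{equation}\label{unif}
\abs{w-u}\le C\gamma\circ u .
\end{equation}
Thus $w$ is a proper mapping onto $\Omega^*$ of degree one. Almost every point has exactly one preimage, and $J_w\ne0$ a.e. The degree formula now forces $J_w>0$ a.e. In the compactly supported case, $w=\id$ outside a small neighborhood of $E$.

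Introduce the measure
\[
\nu(Z)=\int_{u^{-1}(Z)}\Lambda^p+h(J_u).
\]
It is finite on $\Omega^*$, and it is absolutely continuous by Lemma~\ref{monotone}(a).

Let $D$ be an $n$-cell. In Euclidean terms, and in view of~\eqref{ratio}, the control of $w$ says that
\begin{equation}\label{cell}
\abs{Dw}\le C_*\Lambda\ \text{ on }M_D,\qquad
\int_{M_D}\Bigl(\frac{\abs D}{\abs{M_D}\,J_w}\Bigr)^{q}\le C_*\abs{M_D}.
\end{equation}
Put $G=u^{-1}(D^+)\supset M_D$. The mean value of $J_u$ over $G$ is $\tau=\abs{D^+}/\abs G\le C\abs D/\abs{M_D}$. By~\eqref{barrier},
\[
h(J_w)\le C\bigl(1+(\tau/J_w)^q\bigr)\bigl(1+h(\tau)\bigr).
\]
We integrate this over $M_D$, using~\eqref{cell} and then Jensen's inequality:
\[
\int_{M_D}h(J_w)\le C_*\abs G\bigl(1+h(\tau)\bigr)\le C_*\int_G1+h(J_u).
\]
Writing $e=\abs{Dw-Du}^p+\abs{h(J_w)-h(J_u)}$, we conclude that
\begin{equation}\label{main}
\int_{M_D}e\le C_*\,\nu(D^+).
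\end{equation}
By (P3), $C_*$ can be replaced by $C$ when $D^+$ meets no good block.

It remains to sum over the $n$-cells. In the compactly supported case $e$ vanishes away from $E$, so for small $\delta$ only cells and blocks well inside the original bounded domain contribute. The cubes $D^+$ have bounded overlap, and there are three kinds of cells.

The cells contained in $\Reg(L)$ contribute at most a quantity $\eta(K,Q)$, by~\eqref{good}, \eqref{close} and the continuity of $h$. This quantity is independent of $N$ and $\delta$, and it tends to zero as $Q\to\infty$ with $K$ fixed.

The cells for which $D^+$ meets no good block contribute at most $C$ times the $\nu$-measure of the complement of the good blocks. Let $Z_K$ be the set where $\abs{Du}>K$ or $\abs{(Du)^{-1}}>K$. Almost every $x\notin Z_K$ is a point of differentiability of $u$ and a Lebesgue point of $Du$ (in $\mathscr L^p$) and of $h(J_u)$. Taking for $A$ the tangent mapping at $x$, we see that $u(x)$ lies in a good block for all small $\delta$. By dominated convergence, the upper limit of this contribution as $\delta\to0$ is at most $C\int_{Z_K}\Lambda^p+h(J_u)$.

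For each remaining cell, $D^+$ lies within $C\delta$ of the hyperplanes $\{y_i\in N\delta\Z\}$. This neighborhood is a periodic set of density at most $C/N$. Since $\nu$ is absolutely continuous, the upper limit of this contribution is at most $C_*\nu(\Omega^*)/N$.

Altogether,
\[
\limsup_{\delta\to0}\int_\Omega e\;\le\; C\int_{Z_K}\bigl(\Lambda^p+h(J_u)\bigr)+\eta(K,Q)+\frac{C_*\,\nu(\Omega^*)}N .
\]
We make the three terms small by choosing $K$, then $Q$, and then $N$. For small $\delta$ this and~\eqref{unif} give (ii) and (iii). By~\eqref{unif}, the continuous mapping $w-u\in\W^{1,p}(\Omega)$ tends to zero at $\partial\Omega$, which gives (i).
\end{proof}

\section{The Lavrentiev gap, Theorem~\ref{thmlav}}

\begin{proof}[Proof of Theorem~\ref{thmlav}]
Let $u$ have finite energy and boundary values $u_0$. Its degree is one on $u_0(\Omega)$ and zero outside $u_0(\overline\Omega)$. Since $J_u>0$ a.e., it follows that $u(\overline\Omega)\subset u_0(\overline\Omega)$ and that preimages of null sets are null. Hence $v=u_0^{-1}\circ u$ belongs to $\W^{1,p}(\Omega)$ and obeys the chain rule. It has positive Jacobian, and $h(J_v)$ is integrable by~\eqref{barrier} and~\eqref{growth}. Extend $v$ by the identity to $\R^n$.

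Since $\Omega$ is a Lipschitz domain, there is a smooth compactly supported vector field that points strictly inward along $\partial\Omega$. Its flow satisfies $\varphi_t(\overline\Omega)\subset\Omega$ for small $t>0$. Put
\[
v_t=\varphi_t\circ v\circ\varphi_t^{-1}.
\]
This mapping has positive Jacobian and equals the identity outside a compact subset of $\Omega$. It has degree one, so it is an invertible deformation of $\Omega$ onto itself. As $t\to0$, we have $v_t\to v$ uniformly and $Dv_t\to Dv$ in measure. The functions $\abs{Dv_t}^p+h(J_{v_t})$ are equi-integrable by~\eqref{barrier}.

Apply the last assertion of Theorem~\ref{thmapprox} to $v_t$ and take a diagonal sequence. We obtain Lipschitz invertible deformations $w_j\colon\Omega\to\Omega$, equal to the identity near $\partial\Omega$, such that
\[
w_j\to v\ \text{ uniformly and in }\W^{1,p},\qquad h(J_{w_j})\to h(J_v)\ \text{ in }\mathscr L^1 .
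\]

Put $u_j=u_0\circ w_j$. We have $\int_{w_j^{-1}(Z)}J_{w_j}=\abs Z$, and $J_{w_j}\to J_v>0$ in measure. Therefore $\abs{w_j^{-1}(Z)}$ is small, uniformly in $j$, when $\abs Z$ is small. Lusin's theorem, applied to $Du_0$, now gives $Du_0\circ w_j\to Du_0\circ v$ in measure. So $Du_j\to Du$ in measure. Finally, with a constant that depends on $u_0$ and $W$,
\[
\abs{Du_j}^p+\abs{W(Du_j)}\le C\bigl(1+\abs{Dw_j}^p+h(J_{w_j})\bigr).
\]
The right-hand side converges in $\mathscr L^1$, and Vitali's theorem completes the proof.
\end{proof}

\section{Auxiliary results on surgery and extension}\label{secaux}

In the first two lemmas, $g$ is a transverse PL mapping, $D$ is a cell of dimension $d\le n-2$, and $V$ is an open set containing $D^\circ$. Near $D^\circ$ we split the target as $D^\circ\times\R^{n-d}$, and we call the second component of a mapping \emph{normal}. The modified mappings are understood to be PL. A small perturbation makes them transverse without changing the topology of the preimage of $Y^d$.

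\begin{lemma}\label{birth}
Let $g(x)$ lie in an open $n$-cell. Let $\alpha$ be a path in $V\setminus Y^d$ from $g(x)$ to a small disk $\Delta\subset V$ normal to $D^\circ$. Then $g$ can be changed in an arbitrarily small ball about $x$, with new values in $V$, so that $g^{-1}(Y^d)$ gains exactly one $d$-sphere, which is mapped into $D^\circ$.

If $d=0$, its two points have opposite signs. If $d=n-2$, the ball contains a loop whose image represents the conjugate of $\partial\Delta$ by $\alpha$.
\end{lemma}

\begin{proof}
Write the ball as $\{\norm z\le2\}$ in the maximum norm, where $z=(\xi,\zeta)\in\R^{d+1}\times\R^{n-d-1}$. Map $\{\norm z\le1\}$ into $\Delta$ by a small multiple of $(\norm z-\frac12,\zeta)$. The zero set is a $d$-sphere.

On $\{\norm z=1\}$ the first coordinate is positive, so this sphere is mapped null-homotopically into $\Delta\setminus D$. On the shell $1\le\norm z\le2$, first contract its image to the end of $\alpha$. Then go back along $\alpha$, and finally interpolate inside the open $n$-cell to the original values of $g$. The last two assertions can be read off from the formula.
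\end{proof}

\begin{lemma}\label{surgery}
Let $U$ be a connected open set with $g(U)\subset V$. Suppose that $g$ maps $\pi_1(U\setminus g^{-1}(Y^d))$ onto $\pi_1(V\setminus Y^d)$. Let $x_\pm\in U\cap g^{-1}(D^\circ)$ be distinct points near which $g$ is affine. If $d=0$, assume that they have opposite signs.

Then $x_\pm$ are joined by a PL arc in $U$ with the following property. In any neighborhood of the arc, $g$ can be changed, with new values in $V$, so that $g^{-1}(Y^d)$ changes only by a connected sum at $x_\pm$. For $d=0$ this means that the two points disappear. The arc can be chosen to avoid any finite collection of PL arcs that miss $x_\pm$.
\end{lemma}

\begin{proof}
Our model is the mapping
\[
\phi(s,\xi,\zeta)=(1-\abs s,\zeta),\qquad(s,\xi,\zeta)\in\R\times\R^d\times\R^{n-d-1},
\]
near the segment $I=[-1,1]\times\{0\}\times\{0\}$. Its zero set consists of two $d$-planes through the ends of $I$. Subtract from the first component a bump function supported near $I$, which for $\abs s\le1$ and small $\zeta$ equals $2\max\{0,1-\norm\xi/\varepsilon\}$. This removes a disk from each plane and joins the boundaries by a tube. If $d=0$, it removes both zeros. So it suffices to bring $g$ to a form in which its normal component is a multiple of $\phi$.

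Near $x_\pm$ the normal component of $g$ is an affine submersion. Hence there are coordinates that identify neighborhoods of $x_\pm$ with neighborhoods of the ends of $I$, and the normal component with a small positive multiple of $\phi$. The two coordinate systems can be given the same orientation. For $d\ge1$ this is done by reflecting $\xi$, and for $d=0$ it is the assumption on the signs.

Extend the tangential component of $g$ from the two ends over a neighborhood of $I$, with values in $D^\circ$. Together with the multiple of $\phi$, this defines a mapping $g'$ from a neighborhood of $I$ into $V$. It sends the interior of $I$ into $V\setminus Y^d$.

The set $U\setminus g^{-1}(Y^d)$ is connected, since $g^{-1}(Y^d)$ has codimension at least two. By the hypothesis on fundamental groups, the two end pieces of $I$ can be joined in this set by a path whose $g$-image is homotopic in $V\setminus Y^d$, with fixed ends, to the $g'$-image of the middle of $I$. Since $n\ge3$, general position makes the path an embedded arc that avoids the given arcs.

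The two coordinate systems have the same orientation, so they extend over a thin neighborhood of the arc. A thin neighborhood of the middle part deforms onto that part together with its two end cross-sections. By the homotopy extension property, we can therefore change $g$ near the middle part, through mappings into $V\setminus Y^d$, so that it agrees with $g'$ near the whole arc. The modification of the model now applies.
\end{proof}

We turn to the extension result, which takes the place of harmonic replacement. Let $X$ be a compact triangulated PL manifold of dimension $d\le n$, made of regular simplices with unit edges. Let $\mu>0$ be a weight on $X$, and put $m(X)=\int_X\mu$. In the rest of this section $J$ denotes the absolute value of the $d$-dimensional Jacobian, and $q$ is the exponent in~\eqref{barrier}.

\begin{definition}\label{control}
Let $f$ be a continuous mapping of $X$ into a finite union of $d$-cubes. Suppose that $f$ is piecewise polynomial of degree at most $d$, and that almost every point of the target has exactly one preimage. We say that $f$ is \emph{$k$-controlled} if
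\begin{enumerate}[(1)]
\item $\abs{Df}\le k$;
\item $J_f\ge1/k$ a.e.\ on some ball of radius $1/k$ inside a simplex;
\item $\displaystyle\int_X\Bigl(\frac{\mu}{m(X)\,J_f}\Bigr)^q\mu\le k\,m(X)$.
\end{enumerate}
\end{definition}

Condition (3) says that each part of $X$ receives roughly its share of the volume of the target. It passes from nonoverlapping pieces to their union, since the mass of the union is the sum of the masses.

\begin{proposition}\label{inflate}
Let $X$ be connected, of dimension $2\le d\le n$. Suppose that each vertex belongs to at most $k$ simplices, and that $\mu$ varies by a factor of at most $k$ on each simplex. Let $D$ be a unit $d$-cube. Then every $k$-controlled mapping $b\colon\partial X\to\partial D$ extends to a $k'$-controlled mapping $f\colon X\to D$, where $k'$ depends only on $k,d,q$.
\end{proposition}

It is essential that $k'$ depends neither on the number of simplices nor on the topology of $X$.

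\begin{proof}
Constants in this proof depend only on $k,d,q$.

\emph{The collar.} Attach $\partial X\times[0,1]$ to $X$ along $\partial X\times\{0\}$, and give it the weight $\mu(x,t)=\mu(x)$. Call the result $X^+$. There is a PL homeomorphism $X\to X^+$ that sends $x\in\partial X$ to $(x,1)$. The usual proof of the collaring theorem~\cite[Chapter 2]{RS} builds it by pushing the boundary out near one vertex at a time. By the bounded complexity principle, it can be taken uniformly bi-Lipschitz, moving points a bounded distance. So it suffices to define $f$ on $X^+$.

Let $c$ be the center of $D$. On the collar put
\[
\kappa(x,t)=c+t\,(b(x)-c),\qquad\text{so that}\quad J_\kappa=\tfrac12\,t^{d-1}J_b(x).
\]
This mapping covers $D$ once and equals $c$ on $\partial X\times\{0\}$. Extending it by $c$ would give zero Jacobian on $X$. Instead, we cut $X$ open into one long tube and draw the tube into the collar.

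\emph{The tube.} Choose a spanning tree of the graph of $d$-simplices, in which adjacency means sharing a facet. Call a facet \emph{marked} if it is an edge of this tree, or if it is the boundary facet that contains the ball provided by (2) for $b$. In each marked facet fix two small disjoint $(d-1)$-cubes, called \emph{windows}. In the boundary facet we place them well inside that ball. The positions of the windows can be taken from a finite list.

Consider a simplex with $j$ marked facets, and order these cyclically. If $d=2$, use the order along the boundary, both for the facets and for their windows. Cut the simplex into $j$ PL balls, the $i$th of which contains the second window of the $i$th facet and the first window of the next. To see that this is possible, use the PL disk theorem~\cite[Chapter 3]{RS} to identify the simplex with the product of a polygon and a cube, with the windows in the required order around the polygon. Then cut the polygon into sectors.

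By the same theorem, each of these balls is PL homeomorphic to $[0,1]\times[0,1]^{d-1}$, with its two windows going to the two ends by similarities. There are only finitely many configurations, so these homeomorphisms are uniformly bi-Lipschitz.

Glue the balls to each other along the windows only. They form a single chain, which runs once around the spanning tree, from one window of the boundary facet to the other. We call the first of these two windows the \emph{entrance}. In this way an open subset $X'$ of $X$, whose complement is a polyhedron of lower dimension, is identified with a tube
\[
(0,l)\times(0,1)^{d-1}.
\]
The identification is PL, and its derivative and the inverse of its derivative are bounded. The $i$th unit segment of the tube lies in a single simplex, of mass $\mu_i$ say. Each simplex occurs at least once and at most $d+1$ times.

Compress the $i$th segment in the long direction to length $\mu_i/\sum_j\mu_j$. This turns the tube into a unit cube. The derivative of the compression is bounded, and its Jacobian is comparable to $\mu/m(X)$.

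\emph{The extension.} Choose a $(d-1)$-cube $Z_0$ inside the ball from (2) that contains the entrance in its interior. Let $Z=Z_0\times[0,\frac12]$, a box in the collar. The union of $Z$ and a unit cube attached along the entrance is a PL ball. Map this ball onto $Z$ by a fixed PL homeomorphism that is the identity on the top and the sides of $Z$. The rest of its boundary then goes to the bottom $\{t=0\}$.

Composing with the compression, we get a PL homeomorphism $\Psi$ onto the interior of $Z$. Its domain $Z'$ is the union of the interior of $Z$, the open entrance and $X'$. It satisfies
\begin{equation}\label{psi}
\abs{D\Psi}\le C,\qquad J_\Psi\ge\frac{\mu}{C\,m(X)} .
\end{equation}

Define $f=\kappa\circ\Psi$ on $Z'$, $f=\kappa$ on the rest of the collar, and $f=c$ on the rest of $X$. As a point approaches one of the cuts, its image under $\Psi$ approaches $\{t=0\}$, where $\kappa=c$. Hence $f$ is continuous. It is piecewise polynomial of degree at most $d$, and almost every point of $D$ has exactly one preimage. Property (1) follows from~\eqref{psi}. Property (2) holds in $Z_0\times[\frac12,1]$.

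It remains to prove (3). Recall that $(d-1)q<1$ and note that $m(\partial X)\le Cm(X)$. The part of the collar outside $Z$ contributes at most
\[
C\int_0^1t^{-(d-1)q}\,dt\int_{\partial X}\Bigl(\frac{\mu}{m(\partial X)\,J_b}\Bigr)^q\mu\le C\,m(X).
\]
On $Z'$ we have $J_f\ge C^{-1}(t\circ\Psi)^{d-1}J_\Psi$, because $J_b\ge1/k$ on $Z_0$. Using the second inequality in~\eqref{psi} twice, we obtain
\[
\int_{Z'}\Bigl(\frac{\mu}{m(X)J_f}\Bigr)^q\mu
\le C\,m(X)\int_{Z'}(t\circ\Psi)^{-(d-1)q}J_\Psi
=C\,m(X)\int_Zt^{-(d-1)q}\le C\,m(X).\qedhere
\]
\end{proof}

\section{Concluding remarks}

The restriction $q<1/(n-1)$ is used only in Proposition~\ref{inflate}. There a hypersurface is collapsed to a point, and the Jacobian vanishes like the $(n-1)$st power of the distance to it. When $p$ and $q$ are large, invertible deformations of finite energy are homeomorphisms. Connectedness of the preimages of cells can then no longer be enough, and a different method is needed.

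\begin{question}
For which $q\ge1/(n-1)$ does Theorem~\ref{thmlav} remain true with $h(t)=t^{-q}$?
\end{question}

It also matters that the pieces of $w$ may have degree greater than one. A piecewise affine invertible deformation is a homeomorphism, so lowering the degree in Theorem~\ref{thmapprox} to one would answer the original question of Ball and Evans for these mappings. Our argument does not do this. Finally, the triangulation on which $w$ is polynomial depends on $u$, and we make no claim about finite element spaces on prescribed meshes.

\begin{thebibliography}{99}

\bibitem{AKM} S. Almi, S. Kr\"omer and A. Molchanova, \emph{A new example for the Lavrentiev phenomenon in nonlinear elasticity}, Z. Angew. Math. Phys. \textbf{75} (2024).

\bibitem{Ba77} J. M. Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{63} (1977), 337--403.

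\bibitem{Ba81} J. M. Ball, \emph{Global invertibility of Sobolev functions and the interpenetration of matter}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{88} (1981), 315--328.

\bibitem{Ba01} J. M. Ball, \emph{Singularities and computation of minimizers for variational problems}, Foundations of Computational Mathematics, Cambridge Univ. Press, 2001, 1--20.

\bibitem{Ba02} J. M. Ball, \emph{Some open problems in elasticity}, Geometry, Mechanics, and Dynamics, Springer, 2002, 3--59.

\bibitem{BM} J. M. Ball and F. Murat, \emph{$W^{1,p}$-quasiconvexity and variational problems for multiple integrals}, J. Funct. Anal. \textbf{58} (1984), 225--253.

\bibitem{BHMR} M. Barchiesi, D. Henao, C. Mora-Corral and R. Rodiac, \emph{A Lavrentiev phenomenon in the neo-Hookean model}, arXiv:2603.22873.

\bibitem{CHT} D. Campbell, S. Hencl and V. Tengvall, \emph{Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian}, Adv. Math. \textbf{331} (2018), 748--829.

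\bibitem{CDMW} G. Chambers, D. Dotterrer, F. Manin and S. Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. \textbf{31} (2018), 1165--1203.

\bibitem{CN} P. G. Ciarlet and J. Ne\v cas, \emph{Injectivity and self-contact in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{97} (1987), 171--188.

\bibitem{CD} S. Conti and G. Dolzmann, \emph{On the theory of relaxation in nonlinear elasticity with constraints on the determinant}, Arch. Ration. Mech. Anal. \textbf{217} (2015), 413--437.

\bibitem{FG} I. Fonseca and W. Gangbo, \emph{Degree theory in analysis and applications}, Oxford Univ. Press, 1995.

\bibitem{FHM} M. Foss, W. J. Hrusa and V. J. Mizel, \emph{The Lavrentiev gap phenomenon in nonlinear elasticity}, Arch. Ration. Mech. Anal. \textbf{167} (2003), 337--365.

\bibitem{He} S. Hencl, \emph{Ball--Evans approximation problem: recent progress and open problems}, arXiv:2502.01336.

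\bibitem{HP} S. Hencl and A. Pratelli, \emph{Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms}, J. Eur. Math. Soc. \textbf{20} (2018), 597--656.

\bibitem{HV} S. Hencl and B. Vejnar, \emph{Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$}, Arch. Ration. Mech. Anal. \textbf{219} (2016), 183--202.

\bibitem{IKO1} T. Iwaniec, L. V. Kovalev and J. Onninen, \emph{Hopf differentials and smoothing Sobolev homeomorphisms}, Int. Math. Res. Not. (2012), 3256--3277.

\bibitem{IKO2} T. Iwaniec, L. V. Kovalev and J. Onninen, \emph{Diffeomorphic approximation of Sobolev homeomorphisms}, Arch. Ration. Mech. Anal. \textbf{201} (2011), 1047--1067.

\bibitem{OA} OpenAI, \emph{Strong diffeomorphic approximation in three dimensions for $1\le p\le2$} and \emph{Strong diffeomorphic approximation in three dimensions for $p>2$}, preprints, September 2026, github.com/openai/math.

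\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Sch} A. Schrijver, \emph{Combinatorial optimization: polyhedra and efficiency}, Springer, 2003.

\bibitem{Wa} J. J. Walsh, \emph{Monotone and open mappings on manifolds. I}, Trans. Amer. Math. Soc. \textbf{209} (1975), 419--432.

\end{thebibliography}

\end{document}
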